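# A short proof of the Vasseur–Yang vorticity estimate, including the endpoint

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vasseur and Yang proved that, for the three-dimensional Navier–Stokes equations, the part of $|\nabla^n\omega|^{4/(n+2)}$ exceeding $C_nt^{-2}$ is bounded in $L^{1,q}$ by the initial energy, for every $q>1$. We give a short proof that uses no maximal function, no Lorentz interpolation and no De Giorgi iteration, and quotes no Navier–Stokes regularity theorem. It also gives the endpoint $q=1$. In particular, suitable weak solutions satisfy $\nabla^2u\in L^{4/3}_{\rm loc}$.

## 1. Introduction

Write $D=\partial_t+u\cdot\nabla-\Delta$ and $\omega=\operatorname{curl}u$. The Navier–Stokes equations and the local energy inequality are
$$
Du+\nabla p=0,\qquad \operatorname{div}u=0,\qquad D|u|^2+2|\nabla u|^2+2\operatorname{div}(pu)\le0. \tag{1}
$$
A *suitable weak solution* on $(0,T)\times\mathbb R^3$, $0<T\le\infty$, is a Leray–Hopf solution that satisfies (1) in distributions, with $p=(-\Delta)^{-1}\operatorname{div}\operatorname{div}(u\otimes u)$. In particular, $u$ is bounded and weakly continuous with values in $L^2$, and $2\iint|\nabla u|^2\le\|u_0\|_2^2$. As in [VY], smooth solutions are understood to be in this energy class. They are suitable.

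### Previous results

Constantin [C] obtained $\nabla^2u\in L^{s}$ for $s<4/3$, and Lions [L] obtained $L^{4/3,\infty}$. Vasseur [V] and Choi–Vasseur [CV] treated higher derivatives by rescaling along trajectories of the mollified velocity. Set
$$\Phi_n=|\nabla^n\omega|^{4/(n+2)}.$$
Vasseur and Yang [VY, Theorem 1.1] proved
$$
\big\|\Phi_n\mathbf 1_{\{\Phi_n>C_nt^{-2}\}}\big\|_{L^{1,q}((0,T)\times\mathbb R^3)}\le C_{q,n}\|u_0\|_2^2\qquad(q>1) \tag{2}
$$
for smooth solutions and all $n\ge0$, and for suitable weak solutions when $n=1$. They note that their argument misses $q=1$. Yang [Y2] later proved weak-type trace and mixed-norm estimates. To my knowledge, (2) is still the best estimate of its kind, and [VY] together with [Y1] is its only proof. See the introduction of [WWWZ] for a recent account.

### Results

**Theorem 1.** *For each $n\ge0$ there is a constant $C_n$ such that every suitable weak solution on $(0,T)\times\mathbb R^3$ satisfies*
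$$
\int_0^T\!\!\int_{\mathbb R^3}\Phi_n\mathbf 1_{\{\Phi_n>C_nt^{-2}\}}\,dx\,dt\le C_n\int_0^T\!\!\int_{\mathbb R^3}|\nabla u|^2\,dx\,dt\le \frac{C_n}2\|u_0\|_2^2 .
$$

The proof shows that, for almost every $(t,x)$, the function $\omega(t,\cdot)$ is smooth near $x$. This defines $\nabla^n\omega$ for weak solutions. For $n=1$ it agrees with the distributional gradient, which is a function in $L^{5/4}_{\rm loc}$ by linear theory, because $u\cdot\nabla u\in L^{5/4}$.

Since $\|f\|_{L^{1,q}}\le\|f\|_{L^1}$ for $q\ge1$, Theorem 1 contains all cases of (2). The case $n=1$ and the interior elliptic estimate for $-\Delta u=\operatorname{curl}\omega$ also give
$$
\|\nabla^2u\|_{L^{4/3}(K)}\le C_K\big(1+\|u_0\|_2^{3/2}\big),\qquad K\Subset(0,T)\times\mathbb R^3 .
$$

Theorem 1 rests on one local statement. Let $Q_r=(-r^2,0)\times B_r$. Call $(u,p)$ *suitable* on a bounded cylinder if (1) holds there with $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $p\in L^1_tL^2_x$. Suitable weak solutions have this property, since $\|p\|_2\le C\|u\|_4^2$.

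**Proposition 2.** *There are constants $\varepsilon>0$ and $K_0,K_1,\dots$ with the following property. If $(u,p)$ is suitable on $Q_2$ and*
$$\|u\|_{L^{7/4}(-4,0;H^1(B_2))}\le\varepsilon,$$
*then $\|\nabla^n\omega\|_{L^\infty(Q_{1/16})}\le K_n$ for every $n\ge0$.*

### What makes the proof short

The point of Proposition 2 is that its time exponent is below $2$. The pressure-free criteria in [W, CW, WWZ, K, LWZ] require an exponent of at least $2$. They split $u=v+h$ with $h$ harmonic, and [LWZ] identifies the term $h\cdot\nabla h$ as the obstruction. But with Wolf's projection [W], $h$ is a gradient, so $h\cdot\nabla h$ is a gradient too, and the projection removes it. Every remaining term contains $v$. This simplifies both halves of [VY].

* **Global part.** With a subquadratic exponent, the bad sets at different scales can be summed directly. Chebyshev's inequality and a geometric series replace the skewed-cylinder maximal function and its covering lemma [Y1], the $L^\infty_tL^1_x$ vorticity estimate, and the Lorentz interpolation.
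* **Local part.** The equation for $v$ has none of the commutator and remainder terms of [VY, §4–5 and Appendix]. A short induction on scales bounds $v$, and one energy estimate gives all derivatives.

I borrow the mollified trajectories from [V], the projection from [W], the absorption over nested balls from [CW, WWZ], and the induction with a backward heat kernel from [CKN]. Lemma 4 is a variant of a dyadic counting argument in [CDDD]. All these arguments are given in full below.

### Standard tools

We use the Sobolev, Poincaré and Calderón–Zygmund inequalities, Lebesgue's differentiation theorem, and interior estimates for the Laplace and heat equations. We also use the product inequality $\|v\otimes v\|_{H^m}\le C\|v\|_\infty\|v\|_{H^m}$ on balls, and the following linear fact [T, Chapter I, §2].

**Stokes estimate.** *Let $1\le R\le2$ and $F\in H^{-1}(B_R)$. There is a unique pair $(U,q)\in H^1_0\times L^2$ with $-\Delta U+\nabla q=F$, $\operatorname{div}U=0$ and $\int q=0$. Writing $q=\Pi_RF$, we have*
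$$\|\Pi_RF\|_{H^{k+1}(B_R)}\le C\|F\|_{H^k(B_R)},\qquad k=-1,0,1. \tag{3}$$

By scaling, $C$ is independent of $R$. Throughout, suprema in time are essential suprema, and constants $C$ do not depend on the solution.

## 2. Subtracting a smooth field

**Lemma 3.** *Let $(u,p)$ be suitable on a cylinder. Let $h$ be divergence free, with $h,\nabla h,\nabla^2h$ locally bounded. Suppose that $v=u-h$ solves $Dv+\nabla\pi=f$, and that $\partial_th$, $\pi$ and $f$ are locally in $L^1_tL^2_x$. Then*
$$D|v|^2+2|\nabla v|^2+2\operatorname{div}(\pi v)\le2f\cdot v. \tag{4}$$

*Proof.* Put $w=u+v$. Then $h\cdot w=|u|^2-|v|^2$ and
$$Dh=-f-\nabla(p-\pi),\qquad Dw=f-\nabla(p+\pi).$$
Locally, $Dh\in L^1_tL^2_x$ and $Dw\in L^1_tH^{-1}_x$. Mollifying $h$ therefore justifies the product rule
$$D(h\cdot w)+2\nabla h:\nabla w=w\cdot Dh+h\cdot Dw=-2f\cdot v-2\operatorname{div}(pu-\pi v).$$
Subtract this from the inequality in (1). ∎

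Consequently, if $\varphi\ge0$ is smooth and vanishes near the parabolic boundary, then for almost every $t$,
$$
\int\varphi|v|^2(t)+2\int^t\!\!\!\int\varphi|\nabla v|^2\le\int^t\!\!\!\int\Big[|v|^2(\partial_t+u\cdot\nabla+\Delta)\varphi+2\pi v\cdot\nabla\varphi+2\varphi f\cdot v\Big]. \tag{5}
$$
In coordinates centered on a Lipschitz path $\xi(t)$, the equation for $v$ and the inequalities (4), (5) keep their form, with the drift $u$ replaced by $u-\dot\xi$.

## 3. Proposition 2 implies Theorem 1

In this section, $r$ ranges over $2^{\mathbb Z}$.

**Lemma 4.** *Let $0\le\mu\in L^1(\mathbb R^3)$, $\kappa>0$ and $e_r(x)=r\int_{B_{2r}(x)}\mu$. Then*
$$\sum_r r^{-4}\int_{\{e_r>\kappa\}}e_r^{7/8}\,dx\le C\kappa^{-1/8}\int\mu .$$

*Proof.* For a dyadic cube $J$ of side $\ell(J)$, put $\lambda(J)=2\ell(J)\int_J\mu$. The ball $B_{2r}(x)$ meets at most eight dyadic cubes of side $4r$. For one of them, $e_r(x)\le\lambda(J)$ and $x\in3J$. So the left side is at most
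$$
C\sum_{\lambda(J)>\kappa}\ell(J)^{-1}\lambda(J)^{7/8}=2C\int\mu(x)\sum_{J\ni x,\ \lambda(J)>\kappa}\lambda(J)^{-1/8}\,dx .
$$
Passing from a cube to its parent at least doubles $\lambda$. Hence the inner sum is at most $C\kappa^{-1/8}$. ∎

*Proof of Theorem 1.* Fix $\phi\in C_c^\infty(B_1)$ with $\int\phi=1$, and let
$$u_r(t,x)=\int u(t,x+rz)\phi(z)\,dz.$$
This field is divergence free. It is bounded and Lipschitz in $(t,x)$, because $u\in L^\infty_tL^2_x$ and, by the equation, $\partial_tu\in L^\infty_tH^{-3}_x$. Let $X(s)=X_r(s;t,x)$ solve
$$\dot X=u_r(s,X),\qquad X(t)=x.$$
Then $\ddot X$ is bounded, and $x\mapsto X_r(s;t,x)$ preserves Lebesgue measure.

For $4r^2<t<T$, define
$$\tilde u(\tau,z)=r\big[u(s,X(s)+rz)-\dot X(s)\big],\qquad s=t+r^2\tau .$$
Apply Lemma 3 with $h=\dot X$, $\pi=p+\ddot X\cdot x$ and $f=0$, then translate and rescale. This shows that $\tilde u$, with the corresponding pressure, is suitable on $Q_2$. Since $\int\tilde u\phi\,dz=0$, Poincaré's inequality gives
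$$
\|\tilde u(\tau)\|_{H^1(B_2)}^2\le Ce_r(s,X(s)),\qquad\text{where}\quad e_r(s,x)=r\int_{B_{2r}(x)}|\nabla u(s)|^2 .
$$

Put $G_r=e_r^{7/8}\mathbf 1_{\{e_r>\kappa\}}$ and define the bad set
$$
S_r=\Big\{(t,x):\ 4r^2<t<T,\quad r^{-2}\int_{t-4r^2}^tG_r\big(s,X_r(s;t,x)\big)\,ds>\kappa^{7/8}\Big\}.
$$
If $t>4r^2$ and $(t,x)\notin S_r$, then $\int_{-4}^0\|\tilde u\|_{H^1(B_2)}^{7/4}\,d\tau\le C\kappa^{7/8}$. Fix a universal $\kappa$ so small that Proposition 2 applies. Its bounds extend to $\tau=0$ by weak continuity. Thus $\omega(t,\cdot)$ is smooth near $x$ and, with $A_n=K_n^{4/(n+2)}$,
$$
\Phi_n(t,x)\le A_nr^{-4}\qquad\text{whenever } t>4r^2\text{ and }(t,x)\notin S_r. \tag{6}
$$

Chebyshev's inequality, Fubini's theorem and preservation of measure give $|S_r|\le4\kappa^{-7/8}\iint G_r$. Applying Lemma 4 at each time, we obtain
$$
\sum_r r^{-4}|S_r|\le C\iint|\nabla u|^2. \tag{7}
$$
In particular $|S_r|\to0$ as $r\to0$, so (6) applies to almost every point for some $r$.

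Suppose $\Phi_n(t,x)>256A_nt^{-2}$, and choose $r$ with $A_nr^{-4}<\Phi_n(t,x)\le16A_nr^{-4}$. Then $t>4r^2$, so $(t,x)\in S_r$ by (6). Hence, almost everywhere,
$$\Phi_n\mathbf 1_{\{\Phi_n>256A_nt^{-2}\}}\le16A_n\sum_r r^{-4}\mathbf 1_{S_r}.$$
Integrate and use (7). ∎

## 4. Proof of Proposition 2

We take $\varepsilon\le1$ small. Constants $C$ do not depend on $\varepsilon$. Put
$$a(t)=\|u(t)\|_{H^1(B_2)},\qquad g=a+a^{3/2}.$$
The hypothesis gives
$$
\int_{-4}^0a\le C\varepsilon,\qquad\int_{-4}^0a^{3/2}\le C\varepsilon^{3/2},\qquad\|g\|_{L^{7/6}(-4,0)}\le C\varepsilon. \tag{8}
$$
For a field $v$, write
$$E(v;r)=\sup_{-r^2<t<0}\int_{B_r}|v|^2+\iint_{Q_r}|\nabla v|^2 .$$

### Step 1. Removing the harmonic part

For $1\le R\le2$, let $\mathcal P_R=I-\nabla\Pi_R$. By (3), this operator is bounded on $H^{-1}$, $L^2$ and $H^1$ of $B_R$. By uniqueness for the Stokes problem, $\mathcal P_R\nabla q=0$ for every $q\in L^2(B_R)$. On $B_R$, set
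$$h=\nabla\Pi_Ru,\qquad v=u-h=\mathcal P_Ru,\qquad y(t)=\|v(t)\|_{L^2(B_R)} .$$
Taking the divergence of the Stokes system shows that $\Pi_Ru$ is harmonic. So $h$ is harmonic, curl free and divergence free. Moreover,
$$\|h\|_{H^1}+\|v\|_{H^1}\le Ca,\qquad y\le Ca,\qquad\|v\|_3\le C(ya)^{1/2}.$$

Since $\Delta h=0$ and $h\cdot\nabla h=\frac12\nabla|h|^2$, the momentum equation reads
$$
\partial_tu+\nabla\big(p+\tfrac12|h|^2\big)=F,\qquad F:=\Delta v-u\cdot\nabla v-v\cdot\nabla h .
$$
This is an identity in $L^1_tH^{-1}(B_R)$. Apply $\mathcal P_R$ and put $\pi=\Pi_RF$. We get
$$
Dv+\nabla\pi=-v\cdot\nabla h. \tag{9}
$$
Each term of $F$ is a divergence, so (3) gives
$$
\|\pi\|_2\le C\big(\|\nabla v\|_2+\|v\|_3(\|u\|_6+\|h\|_6)\big)\le C\big(a+y^{1/2}a^{3/2}\big). \tag{10}
$$
No term $a^2$ appears in (10). This is what permits a time exponent below $2$.

The fields $h\in L^\infty_tL^2_x$ and $\partial_th=\nabla\Pi_R\partial_tu\in L^1_tH^{-1}_x$ are harmonic in $x$. So on smaller balls, $h$ and all its spatial derivatives are bounded, and $\partial_th\in L^1_tL^2_x$. We use these two facts only qualitatively. In particular, Lemma 3 gives (5) with $f=-v\cdot\nabla h$.

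### Step 2. The energy of $v$ is small

Let
$$Y(R)=\sup_{-R^2<t<0}\|\mathcal P_Ru(t)\|_{L^2(B_R)}.$$
This function is bounded on $[1,2]$, because $u\in L^\infty_tL^2_x$.

Take $\frac12\le\rho<R$ and put $d=R-\rho$. Use (5) with a standard cutoff $\varphi$ that equals $1$ on $Q_\rho$ and is supported in $(-R^2,0]\times B_{R-d/2}$. On its support, $|\nabla h|\le Cd^{-3/2}a$. By (10), the bound $y\le Ca$, and (8),
$$
\begin{aligned}
E(v;\rho)&\le Cd^{-2}\int_{-R^2}^0\big(y^2+y\|v\|_3\|u\|_6+y\|\pi\|_2+y^2a\big)\,dt\\
&\le Cd^{-2}\int_{-R^2}^0\big(ya+(ya)^{3/2}\big)\,dt\\
&\le Cd^{-2}\big(\varepsilon Y(R)+(\varepsilon Y(R))^{3/2}\big).
\end{aligned} \tag{11}
$$

If $\rho\ge1$, then $\mathcal P_\rho u=\mathcal P_\rho v$, because $h$ is a gradient. So $Y(\rho)^2\le CE(v;\rho)$, and Young's inequality gives
$$Y(\rho)^2\le2^{-9}Y(R)^2+C(R-\rho)^{-8}\varepsilon^2 .$$
Iterating along the radii $2-2^{-j}$ yields
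$$Y(1)^2\le C\varepsilon^2\sum_{j\ge0}2^{-9j}2^{8j}\le C\varepsilon^2.$$

From now on, $v$, $h$ and $\pi$ are those of Step 1 with $R=1$. The last bound, (11) with $\rho=\frac12$, and the interior estimates for harmonic functions give
$$
\sup_{-1<t<0}\int_{B_1}|v|^2+\iint_{Q_{1/2}}|\nabla v|^2\le C\varepsilon^2,\qquad\|h(t)\|_{C^m(B_{3/4})}\le C_ma(t). \tag{12}
$$

### Step 3. The field $v$ is bounded

We show that $|v|\le1$ almost everywhere in $Q_{1/4}$.

**The pressure.** The divergence of (9) is
$$-\Delta\pi=\operatorname{div}\operatorname{div}(v\otimes v)+2\operatorname{div}(v\cdot\nabla h).$$
Let $V=v\mathbf 1_{B_{3/4}}$ and write $\pi=\pi_1+\pi_2+\pi_3$, where
$$\pi_1=(-\Delta)^{-1}\operatorname{div}\operatorname{div}(V\otimes V),\qquad\pi_2=2(-\Delta)^{-1}\operatorname{div}(V\cdot\nabla h).$$
For $-1<t<0$ we have $y\le1$. Hence $\|\pi\|_2\le Cg$ by (10), and
$$\|\pi_1\|_2\le C\|v\|_3\|v\|_6\le Cg,\qquad \|\pi_2\|_6\le C\|V\cdot\nabla h\|_2\le Cg.$$
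Since $\pi_3$ is harmonic in $B_{3/4}$, it follows that $|\nabla\pi_3|\le Cg$ on $B_{1/2}$. By Lemma 3, inequality (5) holds on $Q_{1/2}$ with pressure $\pi_1$ and force
$$f=-v\cdot\nabla h-\nabla\pi_2-\nabla\pi_3 .$$

**The frame.** Fix $(t_0,x_0)\in Q_{1/4}$ and solve $\dot\xi=h(t,\xi)$, $\xi(t_0)=x_0$, on $(-1,t_0]$. The path is Lipschitz, and $|\xi-x_0|\le C\varepsilon<\frac18$ by (8) and (12).

Center the spatial coordinates at $\xi(t)$ and shift $t_0$ to $0$, keeping the names of all functions. The new cylinder $Q_{1/8}$ lies inside the old $Q_{1/2}$. On it, the drift in (5) is $v+b$, where
$$b(t,x)=h(t,x)-h(t,0),\qquad |b(t,x)|\le Ca(t)|x| .$$

**The induction.** Let $r_k=2^{-k}$. We claim that
$$E(v;r_k)\le\varepsilon r_k^3\qquad\text{for all }k\ge3. \tag{13}$$
For $k=3,4$ this follows from (12) when $\varepsilon$ is small. Let $N\ge5$, assume (13) for $3\le k<N$, and fix $4\le k<N$.

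Suppose a function $G$ satisfies $\|G\|_{L^1(\mathbb R^3)}\le M$ and $\|G\|_{L^1(B_{r_j})}\le Mr_j^3$ for $3\le j\le k$. Then, for $s\in\{3/2,2\}$,
$$
\|\nabla^2\Delta^{-1}G\|_{L^s(B_{r_k})}\le C\|G\|_{L^s(B_{r_{k-1}})}+CkMr_k^{3/s}. \tag{14}
$$
Indeed, the Calderón–Zygmund inequality handles the part of $G$ in $B_{r_{k-1}}$. The kernel is $O(|x|^{-3})$, so each remaining dyadic annulus in $B_{r_3}$, and the exterior of $B_{r_3}$, contributes at most $CM$ pointwise on $B_{r_k}$.

For almost every $t\in(-r_k^2,0)$, (12) and the induction hypothesis let us apply (14) twice:

* to $G=V\otimes V$, with $M=\varepsilon$ and $s=3/2$;
* to $G=V\cdot\nabla h$, with $M=Ca(t)$ and $s=2$.

Together with the Sobolev inequality $\iint_{Q_r}|v|^3\le Cr^{1/2}E(v;r)^{3/2}$, this gives
$$
\|v\|_{L^3(Q_{r_k})}^2+\|\pi_1\|_{L^{3/2}(Q_{r_k})}\le Ck\varepsilon r_k^{10/3},\qquad\|f(t)\|_{L^2(B_{r_k})}\le Ckg(t)r_k^{3/2}.
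$$
By (8) and Hölder's inequality, $\int_{-r_k^2}^0g\le C\varepsilon r_k^{2/7}$. Therefore
$$
I_k:=\iint_{Q_{r_k}}\Big[\frac{|v|^3+|\pi_1||v|}{r_k^4}+\frac{a|v|^2+|f||v|}{r_k^3}\Big]\le Ck\varepsilon^{3/2}\big(r_k+r_k^{2/7}\big).
$$

Now use (5) with the test function
$$\varphi=\eta(t,x)\,(r_N^2-t)^{-3/2}\exp\Big(-\frac{|x|^2}{4(r_N^2-t)}\Big),$$
where $\eta$ is a fixed cutoff for $Q_{r_4}$ that equals $1$ on $Q_{r_5}$. We have $\varphi\ge cr_N^{-3}$ on $Q_{r_N}$, and $|(\partial_t+\Delta)\varphi|\le C$. Also,
$$\varphi+r_k|\nabla\varphi|\le Cr_k^{-3}$$
on $Q_{r_k}\setminus Q_{r_{k+1}}$ for $4\le k<N-1$, and on all of $Q_{r_k}$ for $k=N-1$. It follows that
$$r_N^{-3}E(v;r_N)\le C\varepsilon^2+C\sum_{k=4}^{N-1}I_k\le C\varepsilon^{3/2}.$$
The constant does not depend on $N$ or $(t_0,x_0)$. For small $\varepsilon$ the right side is at most $\varepsilon$, which proves (13).

Return to the original coordinates. Since $\xi$ is Lipschitz, for large $k$ the moving cylinder of radius $r_k$ contains $(t_0,x_0)+Q_{r_k/2}$. By (13), the mean of $|v|^2$ over the latter cylinder is at most $C\varepsilon\le1$. Lebesgue's differentiation theorem for parabolic cylinders gives $|v|\le1$ almost everywhere in $Q_{1/4}$.

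### Step 4. All derivatives of the vorticity

Since $\operatorname{curl}h=0$, we have $\omega=\operatorname{curl}v$ and $-\Delta v=\operatorname{curl}\omega$. The vorticity equation becomes
$$
\partial_t\omega+h\cdot\nabla\omega-\Delta\omega=\omega\cdot\nabla h-\operatorname{curl}\operatorname{div}(v\otimes v). \tag{15}
$$
We work on balls that shrink at speed $\|h\|_\infty$. Put
$$\sigma(t)=\int_{-1}^t\|h(s)\|_{L^\infty(B_{1/2})}\,ds\le C\varepsilon\le\tfrac1{16},$$
and let $\|\cdot\|_{m,\rho}$ denote the $H^m$ norm on $B_{\rho-\sigma(t)}$. We claim that, for $m\ge0$ and $\frac18\le\rho<R\le\frac14$,
$$
\sup_{-\rho^2<t<0}\|\omega\|_{m,\rho}^2+\int_{-\rho^2}^0\|\omega\|_{m+1,\rho}^2\,dt\le C\int_{-R^2}^0\big(1+\|\omega\|_{m,R}^2\big)\,dt. \tag{16}
$$
In this step, $C$ may depend on $m$, $\rho$ and $R$. No further smallness of $\varepsilon$ is needed.

Assume the right side of (16) is finite, and let $\bar\rho=(\rho+R)/2$. The product inequality, the bound $|v|\le1$, and interior elliptic regularity give
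$$
\|v\otimes v\|_{m+1,\bar\rho}\le C\|v\|_{m+1,\bar\rho}\le C\big(1+\|\omega\|_{m,R}\big). \tag{17}
$$
So (15) shows that $(\partial_t-\Delta)\omega$ is locally in $L^2_tH^{m-1}_x$ on the region $-R^2<t<0$, $|x|+\sigma(t)<\bar\rho$. By interior regularity for the heat equation, $\omega\in L^2_tH^{m+1}_x$ and $\partial_t\omega\in L^2_tH^{m-1}_x$ locally there. This justifies the following energy estimate.

Let $\zeta=\theta(t)\chi(|x|+\sigma(t))$, where $\theta$ and $\chi$ are smooth with values in $[0,1]$. Choose $\theta=0$ near $-R^2$ and $\theta=1$ on $[-\rho^2,0]$. Choose $\chi$ nonincreasing, equal to $1$ on $[0,\rho]$ and supported in $[0,\bar\rho)$. Since $\sigma'\ge|h|$ and $\chi'\le0$,
$$(\partial_t+h\cdot\nabla+\Delta)\zeta^2\le C.$$

For $|\alpha|\le m$, apply $\partial^\alpha$ to (15) and test with $\zeta^2\partial^\alpha\omega$. By (12),
$$|[\partial^\alpha,h\cdot\nabla]\omega|+|\partial^\alpha(\omega\cdot\nabla h)|\le Ca\sum_{|\beta|\le m}|\partial^\beta\omega| .$$
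In the last term of (15), integrate the curl by parts, then use (17) and Young's inequality. For $W=\sum_{|\alpha|\le m}\|\zeta\partial^\alpha\omega\|_2^2$ we obtain
$$
W'+\sum_{|\alpha|\le m}\|\zeta\nabla\partial^\alpha\omega\|_2^2\le CaW+C\big(1+\|\omega\|_{m,R}^2\big).
$$
Since $W$ vanishes initially and $\int a\le C$, Grönwall's inequality proves (16).

Finally, apply (16) for $m=0,1,2,\dots$ with $R=\rho_m$ and $\rho=\rho_{m+1}$, where $\rho_m=\frac18(1+2^{-m})$. For $m=0$ the right side is bounded by (12), and each application bounds the right side of the next. Hence
$$\sup_{-1/256<t<0}\|\omega(t)\|_{H^m(B_{1/16})}\le C_m\qquad\text{for every }m.$$
The Sobolev embedding $H^{n+2}\subset C^n$ proves Proposition 2, and with it Theorem 1. ∎
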